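\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\cond}{\operatorname{cond}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\im}{\operatorname{im}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Exceptional unimodal singularities\\ and the conductor of a K3 fibration}
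\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that the conductor of a smooth, relatively minimal threefold fibered in K3 surfaces is at most 504 times the degree of its Hodge bundle, for any polarization and any singular fibers. The constant is optimal, and equality forces the general fiber to be a compactified Milnor fiber of Arnold's singularity $E_{12}$. A sharp inequality between Chern numbers follows when the components of the fibers have irregularity at most one.
\end{abstract}

\section{Introduction}

Let $\pi : X \to B$ be a morphism from a smooth complex projective threefold onto a smooth curve. We call $\pi$ a {\em K3 fibration} if its general fiber is a K3 surface and $\omega_{X/B} \cong \pi^* \cL$ for a line bundle $\cL$ on $B$. The degree $d$ of the Hodge bundle $\cL$ is the {\em height} of $\pi$. If $\sigma_b$ is the local monodromy around $b \in B$ on the second cohomology of a smooth fiber, then the {\em conductor} of $\pi$ is
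$$
 \cond(\pi) = \sum_{b \in B} a_b, \qquad a_b = \rank(\sigma_b - 1).
$$
The conductor of an elliptic surface is at most $12d$, since the discriminant is a modular form of weight 12. We look for the corresponding inequality for K3 surfaces, which have infinitely many moduli spaces and no list of singular fibers like Kodaira's.

K3 fibrations with large conductor come from the 14 exceptional unimodal singularities. Take a weighted homogeneous equation $f(x_1,x_2,x_3)$ for one of them, with weights $(w_1,w_2,w_3)$, degree $h = w_1+w_2+w_3+1$ and Milnor number $\mu$. The smooth fibers of its unfolding by monomials of degree less than $h$ compactify to K3 surfaces \cite{Pinkham, Looijenga}. Their derived categories and integral Hodge structures are studied by Kobayashi, Mase and Ueda \cite{KMU}. Let $\cL$ be very ample, let $x_i$ take values in $\cL^{w_i}$, and take a general section of $\cL^{h-j}$ as the coefficient of each monomial of degree $j$. Fiberwise compactification and resolution at infinity give a K3 fibration with Hodge bundle $\cL$. The discriminant of the unfolding has degree $\mu h$, so this fibration has $\mu h d$ singular fibers, each with one node. The numbers $\mu h$ are listed in Table \ref{tb:slopes}.

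\begin{table}[ht]
$$
\begin{array}{c|c|c||c|c|c}
 \text{name} & h & \mu h & \text{name} & h & \mu h \\ \hline
 E_{12} & 42 & 504 & Z_{13} & 18 & 234 \\
 E_{13} & 30 & 390 & W_{13} & 16 & 208 \\
 E_{14} & 24 & 336 & Q_{11} & 18 & 198 \\
 Z_{11} & 30 & 330 & Q_{12} & 15 & 180 \\
 Z_{12} & 22 & 264 & S_{11} & 16 & 176 \\
 Q_{10} & 24 & 240 & S_{12} & 13 & 156 \\
 W_{12} & 20 & 240 & U_{12} & 12 & 144
\end{array}
$$
\caption{Conductor per unit height for the exceptional unimodal singularities}
\label{tb:slopes}
\end{table}

Our main result is that the first entry is extremal among all K3 fibrations.

\begin{theorem} \label{th:main}
Every K3 fibration of height $d$ satisfies
$$
 \cond(\pi) \le 504 \, d
$$
and has at most $504 \, d$ singular fibers. If $\cond(\pi) = 504 \, d > 0$, then the monodromy invariant part of the Picard lattice of a very general fiber is $U \oplus E_8$.
\end{theorem}

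The lattice $U \oplus E_8$ is the one spanned by the curves at infinity for $E_{12}$, and the K3 surfaces which it polarizes are the compactified fibers of the unfolding of $x^2+y^3+z^7$ \cite{Looijenga, HU}.

We write $e(-)$ for the topological Euler number. The irregularity of a singular surface means that of a resolution.

\begin{corollary} \label{cr:chern}
Let $\pi$ be a K3 fibration over a curve of genus $g$. If every irreducible component of every fiber has irregularity at most one, then $e(X) \ge 24 \, e(B) - 504 \, d$. Equivalently,
$$
 c_3(X) \ge 21 \, c_1(X) c_2(X) - 960 \, (1-g).
$$
The fibrations constructed from $E_{12}$ attain equality for every $g$.
\end{corollary}

For $B = \bP^1$ and $d = 2$, the extremal example is a crepant resolution of the hypersurface of degree 84 in $\bP(1,1,12,28,42)$. Its Euler number $-960$ is the smallest in the list of Kreuzer and Skarke \cite{KS}. We do not know whether the hypothesis on irregularities in Corollary \ref{cr:chern} is necessary, and we do not treat minimal models with singular total space.

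Inequalities of Arakelov type go in the opposite direction, bounding $d$ in terms of $g$ and the number of singular fibers (see e.g.\ \cite{STZ}). The earlier work closest to ours is that of Borcherds, Katzarkov, Pantev and Shepherd-Barron \cite{BKPS}, who applied quasi-pullbacks of the Borcherds form of weight 12 to families of K3 surfaces. We use their construction, together with the idea of Gritsenko, Hulek and Sankaran \cite{GHS} of lowering the weight by varying a lattice embedding. Nodal fibers in lattice polarized families are counted by coefficients of modular forms in the work of Maulik and Pandharipande \cite{MP}. These methods give bounds for nodal fibrations in terms of a chosen lattice. To our knowledge, neither the optimal constant nor a bound for the conductor with arbitrary singular fibers was known. Related results for Calabi--Yau threefolds are Taylor's bound for elliptic fibrations \cite{Taylor} and the boundedness theorem in \cite{EFGMS}.

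The proof occupies the next three sections. In Section \ref{sc:lattice}, we use Siegel's formula to find an embedding whose orthogonal complement has at most 480 roots, allowing monodromy on the Picard lattice. In Section \ref{sc:form}, this gives a section of $\cL^{2k}$ with $k \le 252$, and we estimate its orders of vanishing. These orders are compared with $a_b$ in Section \ref{sc:fibers}, where Theorem \ref{th:main} and Corollary \ref{cr:chern} are proved.

\section{Embeddings with few roots} \label{sc:lattice}

A {\em root} is a vector of square $-2$. Root lattices are negative definite, $U$ is the hyperbolic plane, and $Q(x) = -x^2/2$.

Let $\Lambda$ be the second integral cohomology of a smooth fiber and $\Gamma \subset O(\Lambda)$ be the monodromy group. Let $T \subset \Lambda$ be the smallest primitive sublattice such that $T_\bC$ contains all parallel transports of the periods of all smooth fibers. Then $T^\perp$ is the Picard lattice of a very general fiber. Set
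$$
 P = (T^\perp)^\Gamma, \qquad V = P^\perp, \qquad N = T^\perp \cap V.
$$
The lattice $P$ contains an ample class, so $N$ is negative definite and {\em has no roots}. One also has $N^\Gamma = 0$. Classes in $P$ extend to rational classes on $X$ by the invariant cycle theorem, so every vanishing cycle lies in $V$.

We assume in this section that the period map is not constant. Then $\rank T \ge 3$.

\begin{proposition} \label{pr:embedding}
There is a primitive embedding of $V$ in an even unimodular lattice $L$ of signature $(2,26)$ such that the action of $\Gamma$ extends to $L$, and the set $R$ of roots of $L$ orthogonal to $T$ has the following properties:
\begin{itemize}
 \item Some irreducible component of $R$ has Coxeter number at least $5$.
 \item $|R| \le 480$, with equality only if $P \cong U \oplus E_8$.
\end{itemize}
\end{proposition}

We first describe the embeddings among which we choose. Take $\eta \in P$ with $\eta^2 > 0$ and a primitive $x \in E_8$ with $x^2 = -\eta^2$. The isotropic vector $\eta + x$ has divisibility one in $P \oplus E_8$, so it lies in a hyperbolic plane. This gives splittings
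$$
 P \oplus E_8 = U \oplus K_0, \qquad \Lambda \oplus E_8 = U \oplus L.
$$
The lattice $V$ is primitive in $L$ with orthogonal complement $K_0$, and $\Gamma$ acts on $L$ fixing $K_0$ pointwise. Put $r = \rank K_0 = \rank P + 6 \ge 7$ and $\Delta = |\det K_0| = |\det P|$. Since $E_8 \cong U^4$ over every $\bZ_p$, cancellation gives
\begin{equation} \label{eq:local}
 K_0 \otimes \bZ_p \cong (P \oplus U^3) \otimes \bZ_p.
\end{equation}
Let $O$ be the orthogonal group of $K_0 \otimes \bQ$, acting trivially on $V$. For every $\xi$ in the finite adelic group $O(\bA_f)$, the lattice $\xi L$ is even, unimodular and $\Gamma$-stable, and it contains $V$ primitively with complement $\xi K_0$. We call these lattices {\em models}. Means over models are taken with respect to the invariant probability measure on $O(\bQ) \backslash O(\bA_f)$.

For any model, write $K_0$ and $K$ for the orthogonal complements of $V$ and $T$, and $R$ for the set of roots of $K$. Then $K$ is an overlattice of $K_0 \oplus N$, with $\rank K \le 25$ and $K^\Gamma = K_0$. No root of $K$ is orthogonal to $K_0$. A general vector in $K_0$ therefore defines a $\Gamma$-stable base of $R$, and $\Gamma$ acts on $R$ by diagram automorphisms.

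\begin{lemma} \label{lm:siegel}
Let $A$ be a negative definite even lattice of rank $r$ which contains $U^j$ over every $\bZ_p$, where $j \ge 3$. The mean number of vectors with $Q = x > 0$ in the adelic translates of a coset in $A^*/A$ is at most
$$
 \frac{\beta_j \, c_r \, x^{r/2-1}}{\sqrt{|\det A|}},
 \qquad \text{where} \quad
 \beta_j = \frac{\zeta(j-1)}{\zeta(j)}, \quad
 c_r = \frac{(2\pi)^{r/2}}{\Gamma(r/2)}.
$$
In particular, the mean number of roots is less than $735/\sqrt{|\det A|}$.
\end{lemma}

\begin{proof}
By Siegel's formula \cite{Weil}, the mean is $c_r x^{r/2-1} |\det A|^{-1/2}$ times the product of the local densities of $Q$ on the coset. Each local density is an average of densities of $U^j$ at $p$-adic integers $n$. These are
$$
 (1-p^{-j}) \sum_{i=0}^{v_p(n)} p^{(1-j)i} \le \frac{1-p^{-j}}{1-p^{1-j}}.
$$
The last assertion follows from $\beta_3 < 1.3685$ and $c_r \le c_{14} < 537$.
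\end{proof}

Let $K_0^\flat$ be the lattice $\{ z \in K_0^* \cap \frac{1}{2} K_0 \mid z^2 \in \bZ \}$ with its form multiplied by $2$. It is an even lattice.

\begin{lemma} \label{lm:large}
If $|R| > 475$, then $K_0$ has at least $180$ roots, or $K_0^\flat$ contains $D_{10}$ or $E_8$.
\end{lemma}

\begin{proof}
Since $\rank K \le 25$, some component $R_1$ of $R$ has Coxeter number at least $20$. Its type is $E_8$, $D_n$ with $n \ge 11$, or $A_n$ with $n \ge 19$. Note that if the $\Gamma$-orbit of a root consists of two orthogonal roots, then their average is their projection to $K_0 \otimes \bQ$, and it is a root of $K_0^\flat$.

Suppose that $R_1$ is $\Gamma$-stable. If the action is trivial, then $R_1 \subset K_0$. If it is non-trivial and $R_1 = D_n$, then $D_{n-1} \subset K_0$. Both cases give at least $180$ roots of $K_0$. If it is non-trivial and $R_1 = A_n$, then the averages of orthogonal pairs form a root system $D_{\lfloor (n+1)/2 \rfloor}$ in $K_0^\flat$.

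If the orbit of $R_1$ has two elements, then $R_1$ is $E_8$, $D_{11}$ or $D_{12}$. The roots of $R_1$ fixed by its stabilizer contain $E_8$ or $D_{10}$, and averaging embeds this system in $K_0^\flat$.

The only other possibility is an orbit $E_8^3$. Then $r \le 9$, and $E_8(3)$ is a direct summand of $K_0$. This contradicts \eqref{eq:local} at $p = 3$.
\end{proof}

\begin{lemma} \label{lm:few}
Some model has $|R| \le 480$, and the inequality can be made strict unless $P \cong U \oplus E_8$.
\end{lemma}

\begin{proof}
If $\Delta = 1$, then $K = K_0 \oplus N$, and $K_0$ can be any even unimodular lattice of rank $r \in \{8, 16, 24\}$. We obtain $|R| = 240$, $480$ and $0$ respectively. The case $r = 16$ is $P \cong U \oplus E_8$.

Let $\Delta \ge 17$. If no model has $D_{10}$ or $E_8$ in $K_0^\flat$, then Lemmas \ref{lm:siegel} and \ref{lm:large} give a model with $|R| \le 475$, because $735/\sqrt{17} < 180$. Otherwise some $K_0^\flat$ contains $A_8$, which is unimodular over $\bZ_2$. This has two consequences. First, $K_0^\flat$ contains $U^3$ over $\bZ_2$, as it does at odd primes by \eqref{eq:local}. Secondly, $\Delta \ge [K_0^\flat : K_0] \ge 2^8$, since $K_0$ maps to the radical of $K_0^\flat / 2K_0^\flat$. Moreover, \eqref{eq:local} shows that $2^6$ divides $\det K_0^\flat$. The mean of the total number of roots in $K_0$ and $K_0^\flat$ is thus less than $735/16 + 735/8 < 180$. As $D_{10}$ has $180$ roots, Lemma \ref{lm:large} again gives a model with $|R| \le 475$.

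For $2 \le \Delta \le 16$, we estimate the mean of $|R|$ itself. The group $K/(K_0 \oplus N)$ has order at most $\Delta$, and the roots in the zero class lie in $K_0$. Write any other root as $\alpha = z + y$ with $z \in K_0^*$ and $y \in N^*$, and choose $\gamma \in \Gamma$ with $\gamma \alpha \ne \alpha$. Then $\alpha - \gamma\alpha \in N$ has $Q \ge 2$. Since $z$ is also the projection of $(\alpha + \gamma \alpha)/2$, we have
$$
 0 < 1 - Q(y) = Q(z) \le 1/2.
$$
Let $y_1, \ldots, y_m$ be the vectors in one class of $N^*/N$ which arise in this way from some model, and put $x_i = 1 - Q(y_i)$. From $Q(y_i - y_j) \ge 2$ we get
$$
 0 \le Q \Big( \sum_i y_i \Big)
  = m \sum_i Q(y_i) - \sum_{i<j} Q(y_i - y_j)
  \le m \Big( 1 - \sum_i x_i \Big).
$$
Hence $\sum_i x_i^{r/2-1} \le 2^{2-r/2}$. By Lemma \ref{lm:siegel}, the mean of $|R|$ is at most
\begin{equation} \label{eq:mean}
 \beta_j \, c_r \, \frac{1 + (\Delta-1) 2^{2-r/2}}{\sqrt{\Delta}}.
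\end{equation}
Take $j = 3$. The maximum of \eqref{eq:mean} over $r \ge 7$ is less than $461$ for $\Delta = 3$ (at $r = 13$), and less than $423$ for $\Delta = 16$ (at $r = 8$). Convexity in $\sqrt{\Delta}$ covers the values in between. If $\Delta = 2$, then $r \equiv \pm 1 \bmod 8$ by Milgram's formula. In this case \eqref{eq:mean} is less than $383$, with $j = 3$ for $r \le 9$ and $j = 6$ for $r \ge 15$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:embedding}]
Start from the model $L$ in Lemma \ref{lm:few}. We may assume that all components of its root system have Coxeter number at most $4$. Since $A_4 \subset U^3$ over every $\bZ_p$, the Hasse--Minkowski theorem gives another model with $A_4 \subset K_0$.

Up to $O(\bQ)$, any two models are joined by a chain of $2$-neighbors. To see this, we follow Kneser \cite{Kneser}. Let $\cU \subset O(\bA_f)$ be the stabilizer of $L$. By \eqref{eq:local}, it contains reflections with every unit spinor norm at every prime. Strong approximation gives $O(\bA_f) = O(\bQ) \cdot \Spin(\bQ_2) \cdot \cU$. Let $\tau \in O(\bQ_2)$ act by $\operatorname{diag}(2, 1/2)$ on a hyperbolic summand of $K_0 \otimes \bZ_2$, so that $\tau L$ is a $2$-neighbor of $L$. The group generated by $\cU_2$ and $\tau$ is open and unbounded, so it contains the image of $\Spin(\bQ_2)$ \cite{Prasad}. This produces the chain.

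Consider the first model in the chain having a component with Coxeter number at least $5$. Its predecessor has at most $4 \cdot 25$ roots in $K$. If $R' \subset R$ is cut out by a sublattice of index two, then $|R| \le 2|R'| + 2 \rank R$. This is the inequality $\dim \mathfrak{p} - \dim \mathfrak{k} \le \rank \mathfrak{g}$ for a symmetric pair. Thus our model has $|R| \le 250$.
\end{proof}

\section{Quasi-pullback of the Borcherds form} \label{sc:form}

Fix a local coordinate $t$ at $b \in B$ and a local generator $\Omega$ of $\cL$, which we also regard as a multi-valued map to $T_\bC$. Set
$$
 \kappa_b = 1 - \lct(X, X_b), \qquad s = - \frac{1}{2\pi} \log |t|,
$$
and let $\cN$ be the logarithm of the unipotent part of $\sigma_b$. By \cite{EFM, Schmid}, one has
\begin{equation} \label{eq:norm}
 (\Omega, \overline{\Omega}) \asymp |t|^{-2\kappa_b} s^j,
\end{equation}
where $j \le 2$ is the largest integer with $\cN^j \ne 0$. The number $d - \sum_b \kappa_b$ is the integral of the Chern form of the Hodge metric. It is zero if the period map is constant, and positive otherwise. Until the last paragraph of this section, we assume the latter and fix $L$ as in Proposition \ref{pr:embedding}.

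Borcherds \cite[Section 10]{Borcherds} constructed a holomorphic function $\Phi$ on the cone over the period domain of $L$ which is a modular form of weight 12 and character $\det$. Its zeros are simple, and are the hyperplanes orthogonal to roots. For a primitive isotropic $u \in L$, the normalization $(\Omega, u) = 1$ identifies the period domain with the tube over the positive cone of $u^\perp/u \cong I\!I_{1,25}$. In the tube coordinate $z$, one has $(\Omega, \overline{\Omega}) = 2 (\Im z)^2$ and an absolutely convergent expansion
\begin{equation} \label{eq:fourier}
 \Phi(z) = \sum_\rho \sum_{n \ge 1} \pm \tau(n) \, e^{2 \pi i n (\rho, z)}.
\end{equation}
Here $\tau$ is Ramanujan's function, and $\rho$ runs over the Weyl vectors of the Weyl chambers. Each $\rho$ is isotropic and has inner product at least one with every positive root.

For a rational vector $\lambda$ in the closed positive cone, put $\hgt(\lambda) = \min_\rho (\rho, \lambda)$. The minimum is attained for any chamber whose closure contains $\lambda$. If $\lambda$ is primitive and isotropic, then $\hgt(\lambda)$ is the Coxeter number of the Niemeier lattice $\lambda^\perp/\lambda$ \cite{Leech}.

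The quasi-pullback \cite{BKPS} is the function
$$
 \Psi(\Omega) = \frac{\Phi(\Omega)}{\prod_{\alpha \in R^+} (\alpha, \Omega)} \bigg|_{T_\bC}.
$$
It has weight $k = 12 + |R|/2 \le 252$ and is $\Gamma$-invariant up to sign. By the definition of $T$, it does not vanish identically on the periods of $\pi$. Hence $D = \Psi(\Omega)^2 \, \Omega^{\otimes 2k}$ is a non-zero section of $\cL^{2k}$ over the set of regular values.

Suppose that $\cN \ne 0$. Its image lies in $T_\bQ$, since $\Gamma$ acts on $T^\perp$ through a finite group. Choose a primitive isotropic $u \in T \cap \im \cN^j$. By the nilpotent orbit theorem, the tube coordinate of $\Omega/(\Omega,u)$ is
\begin{equation} \label{eq:orbit}
 z(t) = \lambda \, \frac{\log t}{2 \pi i} + z_0(t^{1/m}),
\end{equation}
where $z_0$ is holomorphic at the origin, and $\lambda$ is a rational vector in the closed positive cone orthogonal to $R$. By \eqref{eq:norm}, we have $|(\Omega,u)| \asymp |t|^{-\kappa_b}$. If $j = 2$, then $\lambda^2 > 0$. If $j = 1$, then $\lambda = \ell u'$ with $\ell > 0$, where $u, u'$ is a basis of $I = \Lambda \cap \im \cN$. The lattice $V \cap \ker \cN$ is negative semidefinite, with radical $\bZ u$ for $j=2$ and $I$ for $j=1$. In particular,
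\begin{equation} \label{eq:radical}
 \text{a $\sigma_b$-invariant isotropic class in $V$ lies in $\bZ u$ or in $I$, respectively.}
\end{equation}
We set $\lambda = 0$ when $\cN = 0$.

\begin{lemma} \label{lm:order}
The section $D$ extends holomorphically to $B$. Write its order at $b$ as $2(k \kappa_b + \nu_b)$, and let $\mu_b$ be the sum of the Milnor numbers of the rational double points of $X_b$. Then
$$
 \nu_b \ge \frac{\mu_b}{2} + \hgt(\lambda).
$$
\end{lemma}

\begin{proof}
Let $S$ be the set of positive roots in the vanishing lattices of the rational double points. It is disjoint from $R$, since $N$ has no roots. A point with Milnor number $\mu$ and Coxeter number $h$ contributes $\mu h/2$ roots, whose periods are $O(|t|^{1/h})$ by weighted homogeneity. Therefore $\prod_{\alpha \in S} (\alpha, \Omega) = O(|t|^{\mu_b/2})$. The function
$$
 F = \Phi \Big/ \prod_{\alpha \in R^+ \cup S} (\alpha, -)
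$$
is holomorphic. If $\cN = 0$, then $t^{\kappa_b} \Omega$ stays in a compact subset of the cone, on which $F$ is bounded.

If $\cN \ne 0$, then $R^+ \cup S$ is orthogonal to $u$, so the factors in the denominator are affine functions of $z$. Cauchy's estimate bounds $|F(z)|$ by a constant times the maximum of $|\Phi|$ on a ball of fixed small radius around $z$. By \eqref{eq:orbit}, the points of such a ball around $z(t)$ have the form $z_1 + i(s-s_0)\lambda$, where $s_0$ is constant and $\Im z_1$ lies in a fixed compact subset of the positive cone. Now \eqref{eq:fourier} gives $F(z(t)) = O(|t|^{\hgt(\lambda)})$.

In both cases $\Psi(t^{\kappa_b} \Omega) = O(|t|^{\mu_b/2 + \hgt(\lambda)})$. The lemma follows, as $\Psi$ is homogeneous of degree $-k$.
\end{proof}

Define $m_b = 504 (\kappa_b + \nu_b/k)$. Counting the zeros of $D$, we obtain
\begin{equation} \label{eq:sum}
 \sum_{b \in B} m_b = 504 \, d, \qquad m_b \ge 504 \kappa_b + 2 \nu_b.
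\end{equation}
The first condition in Proposition \ref{pr:embedding} is used in the next lemma.

\begin{lemma} \label{lm:height}
If $j = 2$, then $m_b \ge \mu_b + 504 \sqrt{\lambda^2/101}$. If $j = 1$, then $m_b \ge \mu_b + 35 \ell$.
\end{lemma}

\begin{proof}
By Lemma \ref{lm:order}, we have $m_b \ge \mu_b + 504 \hgt(\lambda)/k$. For $j = 1$, the system $R$ embeds in the Niemeier lattice $I^\perp/I$. Its Coxeter number $h$ thus satisfies $h \ge 5$ and $k \le 12 + 12h$. Since $\hgt(\lambda) = h\ell$, the claim follows.

For $j = 2$, let $r_i$ and $h_i$ be the ranks and Coxeter numbers of the components of $R$, with $h_1$ the largest. The projection of a Weyl vector $\rho$ to $\lambda^\perp$ has square $-(\rho,\lambda)^2/\lambda^2$. Its further projection to the span of $R$ is a regular integral weight, so it is at least as long as the Weyl vector of $R$. Hence
$$
 \hgt(\lambda)^2 \ge \lambda^2 \theta, \qquad
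 \theta = \sum_i \frac{r_i h_i (h_i+1)}{12}.
$$
Apply the Cauchy--Schwarz inequality to $k = (12 + r_1 h_1/2) + \sum_{i>1} r_i h_i/2$. Using $h_1 \ge 5$, $r_1 \ge 4$ and $\sum r_i \le 25$, we find
$$
 \frac{k^2}{\theta}
  \le \frac{3(24 + r_1 h_1)^2}{r_1 h_1 (h_1+1)} + \sum_{i>1} \frac{3 r_i h_i}{h_i+1}
  \le 75 + \frac{69}{h_1+1} + \frac{432}{h_1(h_1+1)} < 101. \qedhere
$$
\end{proof}

If the period map is constant, then $\cN = 0$ at every $b$. No fiber has a rational double point, since its vanishing cycles would have zero period and be roots of $N$. We set $\nu_b = 0$ and $m_b = 504\kappa_b$ in this case. Then \eqref{eq:sum} and the inequality in Lemma \ref{lm:order} remain valid.

\section{Singular fibers} \label{sc:fibers}

Let $F_1, \ldots, F_n$ be the components of a singular fiber $X_b$, with irregularities $q_1, \ldots, q_n$. The decomposition theorem shows that $H^3(X_b)$ is pure, so that $b_3(X_b) \le 2 \sum q_i$, and that
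\begin{equation} \label{eq:euler}
 24 - e(X_b) = a_b - 2(n-1) + b_3(X_b).
\end{equation}
We have $a_b \le 21$, since an ample class is invariant. Hence $24 - e(X_b) \le 23$ if all $q_i \le 1$. When $X_b$ has isolated singularities, $24 - e(X_b)$ is the sum of their Milnor numbers, and this sum is at least $a_b$.

\begin{proposition} \label{pr:local}
Every singular fiber satisfies one of the following:
\begin{itemize}
 \item[\rm (A)] Its singularities are isolated, and the sum of their Milnor numbers is at most $504 \kappa_b + 2\nu_b$.
 \item[\rm (B)] One has $m_b > \max(a_b, 17)$. If all $q_i \le 1$, then also $m_b > 24 - e(X_b)$.
\end{itemize}
\end{proposition}

We will use the connectedness principle \cite{Birkar, FS} in the following form. Let $(F, C)$ be a projective normal surface with an effective divisor such that $K_F + C \sim 0$. If the non-klt locus is disconnected, then the pair is log canonical, and the reduced boundary of a dlt model consists of two disjoint smooth curves. This applies to the normalization of a component of a reduced fiber, with its conductor divisor. In particular, if $X_b$ is reduced and has a cusp or an isolated singularity which is not log canonical, then all its other singularities are rational double points.

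\begin{proof}[Proof of Proposition \ref{pr:local}]
We distinguish five cases.

\smallskip
{\em Case 1: $\kappa_b > 0$.}
If $\kappa_b \ge 1/18$, then $m_b \ge 28$ and (B) holds. Suppose that $\kappa_b < 1/18$, so that $X_b$ is reduced.

By Arnold's classification \cite[\S\S 15--16]{AGV}, an isolated critical point in three variables is simple, unimodal, or of weighted order at least one in suitable coordinates for the normalized weights of one of the classes
$$
 J_{3,0}, \ Z_{1,0}, \ W_{1,0}, \ Q_{2,0}, \ S_{1,0}, \ U_{1,0}, \ N_{16}, \ V_{1,0}.
$$
In the last case its log canonical threshold is at most the sum of the weights, which is at most $17/18$. A germ with threshold in $(17/18, 1)$ is therefore exceptional unimodal. This holds without assuming that the critical point is isolated. Indeed, adding general terms of high order makes it isolated and changes the threshold arbitrarily little \cite{DK}, and exceptional unimodal germs are $15$-determined.

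Thus $X_b$ has one exceptional unimodal point, with $\kappa_b = 1/h$, and otherwise only rational double points. Table \ref{tb:slopes} gives $\mu \le 504 \kappa_b$ for this point, and Lemma \ref{lm:order} gives (A).

\smallskip
In the remaining cases $\kappa_b = 0$, so $X_b$ has semi-log canonical hypersurface singularities. These are rational double points, simple elliptic singularities, cusps, double normal crossings, pinch points and degenerate cusps \cite{LR}.

\smallskip
{\em Case 2: only rational double points.}
Then (A) is Lemma \ref{lm:order}.

\smallskip
{\em Case 3: $X_b$ has a cusp $T_{p_1,p_2,p_3}$.}
Its Milnor number is $\mu = p_1+p_2+p_3-1$. By \cite{Gabrielov}, it has a distinguished basis consisting of three chains $\alpha_{i,1}, \ldots, \alpha_{i,p_i-1}$ and two consecutive roots $\alpha$ and $\alpha+\gamma$. Here $\gamma$ spans the radical, and $\alpha$ is joined to each $\alpha_{i,p_i-1}$.

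We have $j = 2$, and $\gamma$ maps to a multiple $cu$ by \eqref{eq:radical}. The product of the reflections in $\alpha$ and $\alpha+\gamma$ translates $z$ by $\pm c \alpha$. The reflections in the chains generate a finite group. Consequently $c \ne 0$, and $\pm\lambda$ is $c$ times the projection of $\alpha$ orthogonal to the chains. After changing all signs if necessary,
$$
 \lambda = |c| \Big( \alpha + \sum_{i=1}^3 \sum_{l=1}^{p_i-1} \frac{l}{p_i} \alpha_{i,l} \Big).
$$
Choose a chamber whose closure contains $\lambda$. By applying an element of the Weyl group of the chains, which fixes $\lambda$, we may assume that all $\alpha_{i,l}$ are positive roots. The root $\alpha$ is positive because $(\alpha, \lambda) = \lambda^2/|c| > 0$. Hence
$$
 \hgt(\lambda) \ge 1 + \sum_i \frac{p_i-1}{2} = \frac{\mu}{2},
$$
and (A) follows from Lemma \ref{lm:order}.

\smallskip
{\em Case 4: $X_b$ has a degenerate cusp.}
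In local coordinates,
$$
 t = x_1 x_2 x_3 + x_1^p + x_2^q, \qquad A := 1 - \frac{1}{p} - \frac{1}{q} \ge \frac{1}{6},
$$
where an infinite exponent means that the term is omitted. We may write $\Omega = v \, d\log x_1 \wedge d \log x_2$ for a unit $v$ with $v(0) = 1$.

Choose small radii $\epsilon_1, \epsilon_2$ with $\epsilon_1^p + \epsilon_2^q \ll \epsilon_1 \epsilon_2$. The torus $\gamma = \{ |x_1| = \epsilon_1, \, |x_2| = \epsilon_2 \}$ lies in the smooth locus of $X_b$. It defines an invariant isotropic vanishing cycle whose period tends to $(2\pi i)^2$.

The fiber $X_t$ contains the graph over the region $|x_1| = |t|^{\xi_1}$, $|x_2| = |t|^{\xi_2}$, where $(\xi_1,\xi_2)$ ranges over any compact subset of the triangle
$$
 \xi_1, \xi_2 > 0, \qquad \xi_1 + \xi_2 < \min(1, p\xi_1, q\xi_2).
$$
This triangle has area $A/2$. Integrating $\Omega \wedge \overline{\Omega}$ over the graph gives
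$$
 \frac{(\Omega, \overline{\Omega})}{|(\Omega,\gamma)|^2} \ge (2A + o(1)) \, s^2.
$$
Thus $j = 2$, and $\gamma \in \bZ u$ by \eqref{eq:radical}. Comparison with \eqref{eq:orbit} shows $\lambda^2 \ge 1/6$, so $m_b \ge 504/\sqrt{606} > 20$ by Lemma \ref{lm:height}.

On the other hand, $a_b \le 20$, because both $\gamma$ and an ample class are invariant. A component through the degenerate cusp is rational, since its minimal resolution has an anticanonical cycle of rational curves. If all $q_i \le 1$, then \eqref{eq:euler} therefore gives $24 - e(X_b) \le 20$. This proves (B).

\smallskip
{\em Case 5: all other fibers.}
There are no cusps or degenerate cusps, but there is a double curve or a simple elliptic point, and $j = 1$. The conductor divisor $\widetilde{C}$ on the normalization of $X_b$ is a disjoint union of elliptic curves by adjunction. A simple elliptic point of type $\widetilde{E}_8$, $\widetilde{E}_7$ or $\widetilde{E}_6$ is weighted homogeneous of degree $\delta = 6, 4, 3$, with Milnor number $10, 9, 8$ respectively. We claim that
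\begin{equation} \label{eq:length}
 \ell \ge \frac{b_0(\widetilde{C})}{2} + \sum_{\text{simple elliptic points}} \frac{1}{\delta}.
\end{equation}

Let $A_I$ be the covolume of the lattice in $\bC$ formed by the limits of the periods of $I$. Then \eqref{eq:orbit} gives $(\Omega, \overline{\Omega}) = 4 \ell A_I s + O(1)$. Now let $E$ be a component of $\widetilde{C}$, or the exceptional curve of a simple elliptic point, and put $\ell_E = 1/2$ or $1/\delta$ accordingly. The fiber $X_t$ contains a region modeled on the bundle of annuli $|t|^{\ell_E} \ll |x| \ll 1$ over $E$. On this region $\Omega$ is asymptotic to $d\log x \wedge \omega_E$, where $\omega_E$ is a non-zero holomorphic form on $E$. These regions are disjoint. Each contributes $(4 \ell_E A_E + o(1)) s$ to $(\Omega, \overline{\Omega})$, where $A_E$ is the covolume of the limit periods of the tubes over loops in $E$. The tubes lie in $I$ by \eqref{eq:radical}, so $A_E \ge A_I$. This proves \eqref{eq:length}.

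If $b_0(\widetilde{C}) \ge 2$, then $m_b \ge 35$ by Lemma \ref{lm:height}, and (B) holds.

If $b_0(\widetilde{C}) = 1$, then $m_b \ge \mu_b + 35/2$. The fiber is irreducible and has at most one simple elliptic point, by the connectedness principle. There are at most four pinch points, since they are the fixed points of an involution of $\widetilde{C}$. Along the double curve, the vanishing cohomology in degree two is built from the anti-invariant part of $H^1(\widetilde{C})$ and one class for each pinch point, so it has dimension at most $6$. The whole vanishing cohomology in degree two has dimension at most $\mu_b + 10 + 6$. This dimension bounds both $a_b$ and $24 - e(X_b)$, so (B) holds.

If $\widetilde{C}$ is empty, then the singularities are isolated. The vanishing lattice of a simple elliptic point is killed by $\cN$, so its root system $E_8$, $E_7$ or $E_6$ embeds in the Niemeier lattice $I^\perp/I$. The Coxeter number $h$ of this lattice is then at least $30$, $18$ or $12$. In each case $2h/\delta$ is at least the Milnor number. Since $\hgt(\lambda) = h \ell$, we obtain (A) from \eqref{eq:length} and Lemma \ref{lm:order}.
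\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Every $m_b$ is non-negative. By Proposition \ref{pr:local}, a singular fiber has $m_b \ge \max(a_b, 1)$. Both bounds now follow from \eqref{eq:sum}.

Suppose that $\cond(\pi) = 504\,d > 0$. Then $a_b = m_b$ for all $b$, and every singular fiber satisfies (A). If the period map is not constant, then $d > \sum \kappa_b$, so $\nu_b > 0$ for some $b$. At that point $m_b = a_b \le 504\kappa_b + 2\nu_b$ forces $k = 252$. Hence $|R| = 480$, and $P \cong U \oplus E_8$ by Proposition \ref{pr:embedding}.

If the period map is constant, then $a_b = 504\kappa_b$ for all $b$. By Case 1 and Table \ref{tb:slopes}, some fiber has an $E_{12}$ point and no other singularity. Its Milnor lattice is unimodular of signature $(2,10)$. The monodromy $\sigma_b$ is trivial on the orthogonal complement, and has the irreducible $42$nd cyclotomic polynomial as its characteristic polynomial on the Milnor lattice. The period is an eigenvector of $\sigma_b$ with eigenvalue different from one, since $\kappa_b = 1/42$. Therefore $T$ is the Milnor lattice and $T^\perp \cong U \oplus E_8$. The group $\Gamma$ preserves the ample cone, whose Coxeter diagram $T_{2,3,7}$ has no symmetry. Hence $P = T^\perp$.
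\end{proof}

\begin{proof}[Proof of Corollary \ref{cr:chern}]
Proposition \ref{pr:local} and \eqref{eq:sum} give
$$
 24 \, e(B) - e(X) = \sum_b \big( 24 - e(X_b) \big) \le 504 \, d.
$$
Since $R^1\pi_* \cO_X = 0$ and $R^2 \pi_* \cO_X \cong \cL^{-1}$, we have $c_1(X) c_2(X) = 24 \chi(\cO_X) = 24(2 - 2g - d)$, which turns this into the second inequality. The fibrations constructed from $E_{12}$ have exactly $504\,d$ singular fibers, each with one node, so they attain equality.
\end{proof}

\end{document}
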